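# Absolute continuity of SRB measures on surfaces without transversality

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every Lipschitz function $u$ on the circle we determine when the SRB measure of $(x,y)\mapsto(\ell x,\lambda y+u(x))$ is absolutely continuous: exactly when $\ell\lambda>1$ and the attractor is not a graph. We also prove absolute continuity for all area-expanding analytic skew products with contracting fibres whose attractor is not a graph, answering a question of Leclerc and Ren, and for all area-expanding non-special analytic Anosov endomorphisms of $\mathbb T^2$. For arbitrary surface endomorphisms and random surface diffeomorphisms, we show that an SRB measure is absolutely continuous as soon as its unstable direction depends on the past.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$, let $\ell\ge2$ be an integer, and let $0<\lambda<1$. The map
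$$T(x,y)=(\ell x,\ \lambda y+u(x))\tag{1}$$
of $\mathbb T\times\mathbb R$ has a unique SRB measure $\mu$, the invariant lift of Lebesgue measure. If $u(x)=v(\ell x)-\lambda v(x)$, the attractor is the graph of $v$.

Bamón, Kiwi, Rivera-Letelier and Urzúa [BKRU] showed that for non-constant Lipschitz $u$ this happens for only finitely many $\lambda$, and that the attractor is an annulus for $\lambda$ near $1$. De Lima and Smania [dLS] extended the underlying finiteness theorem to piecewise expanding maps and observables of bounded variation, with a view to more general skew products.

The basic question is whether this cohomological degeneracy is the only obstruction to $\mu$ being absolutely continuous once $T$ expands area. The question is delicate. For $\ell=2$ and a step function $u$, (1) is the fat baker's map [AY]. Its fibre measures are Bernoulli convolutions, which are singular when $1/\lambda\in(1,2)$ is a Pisot number.

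### Previous results

- Tsujii [T1] proved absolute continuity for $\ell\lambda>1$ and *generic* $u\in C^2$. The extensions in [Ra, T2, AGT, GPU] assume transversality or concern typical maps.
- For every *analytic* $u$, Ren [Re] proved that either the attractor is a graph or $\dim\mu=\min\{2,1+\log\ell/\log(1/\lambda)\}$.
- For nonlinear analytic skew products, Leclerc and Ren [LR] proved polynomial Fourier decay of $\mu$ unless the attractor is a horizontal graph. They asked [LR, §1.1] whether $\mu$ must be absolutely continuous if the attractor is not a graph and $|\det DT|>1$ everywhere.
- Brown and Rodriguez Hertz [BRH] showed that hyperbolic stationary measures on surfaces with random stable direction are finitely supported or SRB. For dissipative systems, SRB has been improved to absolute continuity under quantitative expansion and volume hypotheses [BLOR1, BLOR2, BZ].

### New results

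**Theorem 1.** *Let $T$ be given by (1).*

*(a) Let $u:\mathbb T\to\mathbb R$ be Lipschitz. Then $\mu$ is absolutely continuous if and only if $\ell\lambda>1$ and there is no Lipschitz $v:\mathbb T\to\mathbb R$ with $u(x)=v(\ell x)-\lambda v(x)$. If $u$ is not constant, $\mu$ is absolutely continuous for all but finitely many $\lambda\in(1/\ell,1)$.*

*(b) Let $u$ have bounded variation and let $\ell\lambda>1$. Then $\mu$ is absolutely continuous unless*
$$u(x)=v(\ell x \bmod 1)-\lambda v(x)+s(x),$$
*where $v$ is absolutely continuous on $[0,1]$ and $s'=0$ almost everywhere.*

The fat baker's map shows that the term $s$ is needed in (b).

A *past* of a point is a backward orbit, that is, a point of the inverse limit lying over it. Unstable curves are attached to pasts. An Anosov endomorphism is *special* if its unstable direction at each point is the same for all pasts.

**Theorem 2.** *Let $T$ be real analytic and of one of the following types.*

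*(i) $T(x,y)=(f(x),g(x,y))$ maps $\mathbb T\times J$ into itself, where $J$ is a compact interval, $|f'|>1$ and $0<|\partial_yg|<1$. The attractor is not the graph of an analytic function.*

*(ii) $T$ is a non-special Anosov endomorphism of $\mathbb T^2$ with one-dimensional stable direction.*

*Let $\mu$ be the SRB measure, with exponents $\chi^s<0<\chi^u$. If $\int\log|\det DT|\,d\mu>0$, then $\mu$ is absolutely continuous. In all cases the Kaplan–Yorke formula $\dim\mu=\min\{2,1+\chi^u/|\chi^s|\}$ holds.*

The next theorem needs no uniform hyperbolicity. As usual, $\mu$ is *SRB* if its lift $\hat\mu$ to the natural extension has absolutely continuous conditional measures on unstable manifolds [QXZ, BRH]. *Random diffeomorphisms* are i.i.d. $C^2$ diffeomorphisms of a closed surface with $\log^+\|f^{\pm1}\|_{C^2}$ integrable.

**Theorem 3.** *Let $\mu$ be an ergodic SRB measure with exponents $\chi^s<0<\chi^u$. Assume that it is either compactly supported and invariant under a $C^2$ local diffeomorphism of a surface, or stationary for random diffeomorphisms. Then at least one of the following holds:*

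1. *$\mu$ is absolutely continuous with respect to area;*
2. *the unstable direction is $\hat\mu$-almost surely a function of the point of the surface.*

*For an analytic local diffeomorphism, "unstable direction" may be replaced by "germ of the unstable curve".*

**Corollary 4.** *Let $\mu$ be an ergodic stationary measure for random diffeomorphisms, with $\chi^s<0<\chi^u$. If there is no $\mu$-measurable, almost surely invariant line field, then $\mu$ is finitely supported or absolutely continuous.*

### Method

We do not estimate how many unstable curves are nearly tangent. We use instead that a singular measure forces *exact* tangency almost everywhere (§2). This idea comes from geometric measure theory [Al, ACP, DMMPR]. We then show that exact tangency is incompatible with area expansion. In the analytic case this follows from a rigidity argument on a solenoid (§3). In low regularity it follows from entropy growth for the pair (height, slope) (§4).

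The method gives no regularity of the density, and we do not decide whether the attractors have interior.

## 2. Singular measures swept out by curves

Let $(\Omega,P)$ be a standard probability space, and let $\gamma_\omega:I_\omega\to\mathbb R$ be a measurable family of right-continuous functions on open intervals. Let $\hat\mu\ll dx\otimes P$ be a finite measure on $\{(x,\omega):x\in I_\omega\}$. Put
$$p(x,\omega)=(x,\gamma_\omega(x)),\qquad \mu=p_*\hat\mu .$$
Call a function of $(x,\omega)$ *determined* if it agrees $\hat\mu$-a.e. with a measurable function of $p$.

If a real function $\phi$ is not determined, then disintegrating $\hat\mu$ over $\mu$ gives rationals $s<t$ such that
$$p_*(\hat\mu|_{\{\phi<s\}})\quad\text{and}\quad p_*(\hat\mu|_{\{\phi>t\}})\quad\text{are not mutually singular.}\tag{2}$$

The first lemma is a form of a known fact about planar measures [Al, ACP]. We give a short proof that allows discontinuous curves.

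**Lemma 5.** *If $\mu$ is singular and $\gamma_\omega'(x)$ exists $\hat\mu$-a.e., then $\gamma'_\omega(x)$ is determined.*

*Proof.* Otherwise take $s<t$ as in (2), with $\phi=\gamma'_\omega(x)$. Let $E_n^+$ be the set of $(x,\omega)$ at which the density of $\hat\mu$ is at most $n$ and
$$\frac{\gamma_\omega(x')-\gamma_\omega(x)}{x'-x}\ge t\qquad\text{for all }x'\in I_\omega\text{ with }0<|x'-x|<1/n .$$
Define $E_n^-$ in the same way, with "$\le s$". For some $n$, the images of $\hat\mu|_{E_n^\pm}$ are not mutually singular. This remains true after restricting $x$ to a suitable interval of length less than $1/n$. Call the restricted sets $E^\pm$, and write the image measures as $\mu^\pm=\int\delta_x\otimes\mu_x^\pm\,dx$.

Fix $\omega,\omega'$. On the set of $x$ with $(x,\omega)\in E^+$ and $(x,\omega')\in E^-$, all difference quotients of $\gamma_\omega-\gamma_{\omega'}$ are at least $t-s$. So the part of this set where $|\gamma_\omega-\gamma_{\omega'}|\le r$ has length at most $2r/(t-s)$. Integrating over $\omega,\omega'$ gives
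$$\int\frac{\mu^-_x([y-r,y+r])}{2r}\,d\mu^+(x,y)\le\frac{n^2}{t-s}.$$
By Fatou's lemma, the integrand has finite lower limit as $r\to0$ at $\mu^+$-almost every point.

But $\mu^-$ is singular, so almost every $\mu^-_x$ is singular. Hence the integrand tends to infinity $\mu^-$-almost everywhere. Thus $\mu^+\perp\mu^-$, a contradiction. ∎

For higher derivatives we use a theorem of De Philippis, Marchese, Merlo, Pinamonti and Rindler. To a Radon measure $\nu$ on a Carnot group $\mathbb G$ they attach its *decomposability bundle*, a field of homogeneous subgroups $V(\nu,\cdot)$. By its definition [DMMPR, §3], it has the following property. Suppose $\nu=\int\nu_\omega\,dP$, where each $\nu_\omega$ is absolutely continuous with respect to length on a Lipschitz horizontal curve. Then, for almost every $\omega$, the direction of that curve lies in $V(\nu,\cdot)$ at $\nu_\omega$-almost every point.

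They prove that Lipschitz maps are Pansu differentiable along $V(\nu,\cdot)$ at $\nu$-almost every point. They also prove that Pansu differentiability $\nu$-a.e. of all Lipschitz maps forces absolute continuity [DMMPR, Theorems 1.1 and 1.2]. Together these give:

**Fact.** *If $V(\nu,\cdot)=\mathbb G$ at $\nu$-almost every point, then $\nu$ is absolutely continuous with respect to Haar measure.*

This is needed only for Theorem 2 and the last sentence of Theorem 3.

**Lemma 6.** *If $\mu$ is singular and the $\gamma_\omega$ are $C^\infty$, then every derivative $\gamma^{(k)}_\omega(x)$ is determined.*

*Proof.* The first derivative is determined by Lemma 5. Suppose that the derivatives of order at most $k$ are determined and that $\gamma^{(k+1)}$ is not. Then
$$j^k\gamma_\omega(x):=(x,\gamma_\omega(x),\dots,\gamma_\omega^{(k)}(x))=\Theta(p(x,\omega))$$
for a measurable map $\Theta$. Let $\mu^-,\mu^+$ be the measures in (2) for $\phi=\gamma^{(k+1)}$, and put $\nu=\Theta_*(\mu^-\wedge\mu^+)\ne0$.

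The jet space $\mathbb R^{k+2}$, with coordinates $(x,y_0,\dots,y_k)$, is a Carnot group whose Haar measure is Lebesgue measure. Its horizontal layer is spanned by
$$X=\partial_x+\sum_{i<k}y_{i+1}\partial_{y_i},\qquad Y=\partial_{y_k}.$$
The curve $j^k\gamma_\omega$ is horizontal, with velocity $X+\gamma_\omega^{(k+1)}Y$.

Each of $\Theta_*\mu^\pm$ is an integral of absolutely continuous measures on these curves. Multiplying by $d\nu/d\Theta_*\mu^\pm$ gives two such decompositions of $\nu$. So at $\nu$-almost every point, $V(\nu,\cdot)$ contains directions $X+aY$ and $X+bY$ with $a<s<t<b$. These generate the whole group.

By the Fact, $\nu$ is absolutely continuous. So is its projection $\mu^-\wedge\mu^+\le\mu$ to the plane, a contradiction. ∎

**Proof of Theorem 3.** The dynamics sends the absolutely continuous part of $\mu$ to an absolutely continuous measure that is dominated by $\mu$ and has the same mass. That part is therefore invariant (or stationary). By ergodicity, $\mu$ is either absolutely continuous or singular. Assume that it is singular.

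Restrict to a chart, and rotate coordinates so that the unstable direction is almost surely not vertical. Only countably many rotations fail to achieve this. Take a measurable partition of the natural extension subordinate to unstable manifolds. Cut each atom, up to a null set, into countably many pieces lying on graphs. Let $\Omega$ be the space of pieces, with the quotient measure. The SRB property says precisely that $\hat\mu\ll dx\otimes P$. Lemma 5 now gives the second alternative.

For an analytic map, local unstable manifolds are analytic, since the graph transform can be applied to a holomorphic extension. In an analytic chart, Lemma 6 shows that their Taylor series, and hence their germs, are determined. ∎

**Proof of Corollary 4.** By [BRH, Theorem 3.1], an ergodic hyperbolic stationary measure has a non-random stable direction, or is finitely supported, or is SRB. A non-random stable or unstable direction is an almost surely invariant line field. So Theorem 3 applies whenever $\mu$ is not finitely supported, and gives absolute continuity. ∎

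## 3. Analytic systems: proof of Theorem 2

Let $A$ be either an integer with $|A|\ge2$ (and put $d=1$), or an integer $2\times2$ matrix with eigenvalues $0<|\lambda_s|<1<|\lambda_u|$ (and put $d=2$). In both cases $A$ is irreducible over $\mathbb Q$. The solenoid
$$G=\{(z_n)_{n\le0}: z_n\in\mathbb T^d,\ Az_{n-1}=z_n\}$$
is a compact connected group on which $A$ acts as an automorphism. Its dual group is $\hat G=\bigcup_n(A^t)^{-n}\mathbb Z^d\subset\mathbb Q^d$.

Write $\pi z=z_0$, and $\iota v=(A^nv\bmod\mathbb Z^d)_{n\le0}$ for $v\in\mathbb R^d$. Let $e$ be an expanding eigenvector of $A$. No nonzero rational vector is orthogonal to $e$, so $\iota(\mathbb Re)$ is dense in $G$.

**Lemma 7.** *Let $0\neq a\in\ker\pi$. Let $\mathcal E$ be a family of closed subsets of $G$ such that $AE\in\mathcal E$ whenever $E\in\mathcal E$. If every member is invariant under translation by $A^na$ for all $n\ge0$, then every member is empty or equal to $G$.*

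*Proof.* Since $A^nE$ is invariant under $a$, the set $E$ is invariant under $A^{-n}a$. It therefore suffices to show that $\{A^na:n\in\mathbb Z\}$ generates a dense subgroup.

Its annihilator is invariant under $(A^t)^{\pm1}$. Suppose the annihilator is nonzero. By irreducibility it contains $q\mathbb Z^d$ for some integer $q\geq1$, hence it contains $q\hat G$. Thus $qa=0$.

The $q$-torsion of $G$ has at most $q^d$ elements, and $A$ permutes them. So $a$ is periodic under $A$. Since $a_0=0$, this forces $a=0$, a contradiction. ∎

**Proposition 8.** *Under the hypotheses of Theorem 2, two different pasts of the same point never have the same germ of unstable curve.*

For affine fibres this is the dichotomy used in [RS, Re].

*Proof in case (i).* Let $A=\deg f$, and let $\varphi$ be a circle homeomorphism with $f\circ\varphi=\varphi\circ A$. Fibre contraction gives a continuous $S:G\to J$ with
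$$S(Az)=g(\varphi(\pi z),S(z)).\tag{3}$$
This identifies $G$ with the inverse limit of $T$, with $z$ lying over $(\varphi(\pi z),S(z))$. The unstable curve of $z$ is the image of $z+\iota\mathbb R$. Its lift is the graph of an analytic function on $\mathbb R$.

Suppose that $z\ne z'$ have the same point and the same germ. Then $a=z'-z\in\ker\pi$. Analytic continuation gives $S(z+a+\iota t)=S(z+\iota t)$ for all $t$, so $S(\cdot+a)=S$ by density. By (3), $S(\cdot+A^na)=S$ for all $n\ge0$.

For $b\in\ker\pi$ put
$$E_b=\{w\in G:S(w+b)=S(w)\}.$$
Since $g(x,\cdot)$ is injective, (3) gives $AE_b=E_{Ab}$. By Lemma 7, each $E_b$ is empty or equal to $G$.

The real continuous function $S(\cdot+b)-S$ has Haar mean zero and $G$ is connected, so $E_b$ is not empty. Hence $S(w)$ depends only on $\pi w$. The attractor is then a graph, and this graph is analytic because it is an unstable curve. This contradicts (i).

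*Proof in case (ii).* Write a lift of $T$ as $\tilde T=A+\psi$, with $\psi$ periodic. We use the standard conjugacy of inverse limits [AH]. The matrix $A$ is as above, and there is a continuous $S:G\to\mathbb R^2$ such that, with $\Pi z=\pi z+S(z)$,
$$S(Az)=AS(z)+\psi(\Pi z).\tag{4}$$
Moreover $z\mapsto(\Pi A^nz)_{n\le0}$ is a homeomorphism onto the inverse limit of $T$.

Let a superscript $u$ denote the component along $e$ in the eigenspace splitting of $A$. Iterating (4) gives
$$S^u(z)=-\sum_{n\ge0}A^{-n-1}\psi^u(T^n\Pi z),$$
so $S^u(z)$ depends only on $\Pi z$. The lifted unstable curve of $z$, translated to start at $0$, is
$$c_z(t)=te+S(z+\iota(te))-S(z).$$

Suppose that $z\neq z'$ have the same point and the same germ. The arclength parametrizations of the two curves are analytic on $\mathbb R$, so the curves coincide. If $c_z(t)=c_{z'}(t')$, then $\Pi(z+\iota(te))=\Pi(z'+\iota(t'e))$. Comparing components along $e$ then gives $t=t'$.

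Thus, with $a=z'-z$, the function $S(\cdot+a)-S$ is constant on a dense line. It is therefore constant, and it vanishes because its mean is zero. Now $\Pi z=\Pi z'$ gives $a\in\ker\pi$, and (4) gives $S(\cdot+A^na)=S$ for $n\ge0$.

For $b\in\ker\pi$ and $v\in\mathbb R^2$ put
$$E_{b,v}=\{w:S(w+b+\iota v)+v=S(w)\}.$$
For any lift $\tilde w$ of $\pi w$, equation (4) reads $\tilde T(\tilde w+S(w))=A\tilde w+S(Aw)$. Since $\tilde T$ is injective, $AE_{b,v}=E_{Ab,Av}$. By Lemma 7, each $E_{b,v}$ is empty or equal to $G$.

Finally, take any $w,w'$ with $\Pi w=\Pi w'$. Put $v=S(w)-S(w')$ and $b=w'-w-\iota v$. Then $b\in\ker\pi$ and $w\in E_{b,v}$. So $E_{b,v}=G$, and therefore $c_w=c_{w'}$. Thus $T$ is special, contradicting (ii). ∎

**Proof of Theorem 2.** Let $F\ge0$ be the folding entropy of $\mu$, that is, the conditional entropy of a point given its image. We use three known results for $C^2$ local diffeomorphisms of closed surfaces, applied to a hyperbolic ergodic SRB measure:

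- Pesin's formula $h_\mu=\chi^u$ [QXZ];
- Liu's inequality $h_\mu\le F+|\chi^s|$ [L];
- Shu's theorems that $\mu$ is exact dimensional, with $\dim\mu=1+(h_\mu-F)/|\chi^s|$ [S1, S2].

They apply in case (i) after extending the fibre maps smoothly to circle diffeomorphisms.

Suppose that $\mu$ is not absolutely continuous. By Theorem 3 and Proposition 8, the past is almost surely determined by the point. So $F=0$. Hence
$$\int\log|\det DT|\,d\mu=\chi^u+\chi^s\le0\qquad\text{and}\qquad\dim\mu=1+\chi^u/|\chi^s|.$$
If instead $\mu$ is absolutely continuous, then $\dim\mu=2$, and Shu's formula gives $\chi^u\ge|\chi^s|$. Both assertions follow. ∎

## 4. The entropy argument

In this section $T$ is given by (1), and $u$ has bounded variation on $I=[0,1)$. We may assume that $u$ is right-continuous.

Let $x=x_0$ be uniform in $I$. Independently, let $\omega=(\omega_1,\omega_2,\dots)$ be i.i.d. uniform digits in $\{0,\dots,\ell-1\}$, with law $P$ and shift $\sigma$. Write $\omega_i^j=(\omega_i,\dots,\omega_j)$ and put
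$$x_n=\frac{x_{n-1}+\omega_n}{\ell},\qquad S(x,\omega)=\sum_{n\ge1}\lambda^{n-1}u(x_n).$$
Then $\mu$ is the law of $(x,S)$. It is ergodic, so as in §2 it is absolutely continuous or singular.

For fixed $\omega$ the series converges in variation norm. Hence, almost everywhere,
$$S'(x,\omega):=\partial_xS(x,\omega)=\sum_{n\ge1}\lambda^{n-1}\ell^{-n}u'(x_n).$$

**Proposition 9.** *If $\ell\lambda>1$ and $\mu$ is singular, then $S'$ is almost surely a function of $x$.*

The proof adapts Hochman's entropy growth method [H], and its use in [BHR], to an anisotropic filtration of the plane of heights and slopes. The exponential separation that this method usually assumes is obtained here from the base coordinate.

### 4.1. Notation and entropy rates

Put $Z=(S,S')$ and $D=\operatorname{diag}(\lambda,\lambda/\ell)$, and let $Z_n=(S_n,S'_n)=Z(x_n,\sigma^n\omega)$. Then $Z$ is integrable and
$$Z=B_n+D^nZ_n,\tag{5}$$
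where $B_n$ is a function of $(x,\omega_1^n)$. The pair $(x_n,\sigma^n\omega)$ has the same law as $(x,\omega)$. The point $x_n$ carries the same information as $(x,\omega_1^n)$. Let $\nu_t$ be the law of $Z(t,\omega)$ for fixed $t$.

Let $\langle y\rangle_r$ be the dyadic interval containing $y$ whose length lies in $(r/2,r]$. For $v\in\mathbb R^2$ define the level-$n$ cell
$$[v]_n=\langle v_1\rangle_{\lambda^n}\times\langle v_2\rangle_{(\lambda/\ell)^n}.$$
These partitions are nested. Write $[S]_n$ and $[S']_n$ for the two factors of $[Z]_n$, and $H_n(\eta)$ for the entropy of a measure $\eta$ at level $n$. We use the supremum norm. Implicit constants may depend on $\ell,\lambda,u$.

A lattice-valued variable with bounded first moment has bounded entropy. This gives the following fact.

**(E)** *If $V'$ is $\mathcal G$-measurable and $\mathbb E|D^{-n}(V-V')|=O(1)$, then $H([V]_n\mid\mathcal G)=O(1)$.*

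So conditional entropy at level $n$ changes by $O(1)$ when we add a known vector, or a vector $D^nU$ with $\mathbb E|U|=O(1)$. Also, $[D^jV]_{j+n}$ and $[V]_n$ determine each other up to $O(1)$ choices.

The next lemma is a version of the projection entropy formula of Feng and Hu [FH].

**Lemma 10.** *For $Y\in\{S,S',Z\}$,*
$$\tfrac1nH([Y]_n\mid x)\to h(Y):=\log\ell-H(\omega_1\mid x,Y).$$

*Proof.* Put $\phi=H(\omega_1\mid x,Y)$. By (5), the data $(x,\omega_1^j,Y)$ and $(x_j,Y_j)$ determine each other. The chain rule gives
$$H(\omega_1^n\mid x,Y)=n\phi.\tag{6}$$

Given $\varepsilon>0$, choose probability vectors $p(\cdot\mid t,y)$, with $\log p$ bounded and uniformly continuous, such that $\mathbb E[-\log p(\omega_1\mid x,Y)]<\phi+\varepsilon$. From $(x_j,[Y]_n)$ we can compute $Y_j$ with error at most $\lambda^{n-j}$. Using $p$ as a predictor gives
$$H(\omega_{j+1}\mid x_j,[Y]_n)\le\phi+2\varepsilon$$
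when $n-j$ is large. With (6), this shows that $H(\omega_1^n\mid x,[Y]_n)=n\phi+o(n)$.

By (5) and (E), $H([Y]_n\mid x,\omega_1^n)=O(1)$. The lemma follows by computing the mutual information of $\omega_1^n$ and $[Y]_n$, given $x$, in two ways. ∎

**For the rest of §4, assume that Proposition 9 fails.** So $\ell\lambda>1$, $\mu$ is singular, and $S'$ is not a function of $x$. We record three consequences.

First, by Lemma 5, $S'$ is a function of $(x,S)$. Since $S$ is bounded, Lemma 10 gives
$$h:=h(Z)=h(S)\le\chi:=\log(1/\lambda)<\log\ell.\tag{7}$$

Second, $h(S')>0$. Otherwise (6) would make $\omega$ independent of $(x,S')$, and $S'$ would be a function of $x$. Hence, for some $\kappa>0$,
$$H(\langle S'\rangle_{\ell^{-q}}\mid x)=\kappa q+o(q).\tag{8}$$

Third, consider the set of $t$ for which $S'(t,\cdot)$ is almost surely constant. By (5), up to a null set, it contains its preimage under $t\mapsto\ell t$. It is not conull, so by ergodicity
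$$S'(t,\cdot)\text{ is not almost surely constant, for almost every }t.\tag{9}$$

### 4.2. Convolution increases entropy

**Lemma 11.** *For every $c>0$ there is $\varepsilon>0$ such that the following holds for all large $k$. Let $x$ be uniform in $I$, and let $\eta$ be a random probability measure on $[0,1]^2$, coupled to $x$ in any way. Then*
$$\mathbb EH_k(\eta)\ge ck\quad\Longrightarrow\quad\mathbb EH_k(\eta*\nu_x)\ge(h+\varepsilon)k.$$

*Proof.* Take $\omega$ independent of $(x,\eta)$.

**Step 1: active levels.** Given $\eta$, form a *$j$-pair* $(V^0,V^1)$ as follows. Choose a level-$j$ cell according to $\eta$, then choose two independent points from $\eta$ conditioned on that cell. The *vector* of the pair is $v=D^{-j}(V^1-V^0)$, and $|v|\le1$.

Put $\theta=(\lambda/\ell)^s$, with $s$ an integer to be chosen. Call $j$ *active* if $\mathbb P(|v|>\theta\mid\eta)>\theta$. Denote this event by $\mathcal A_j$.

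If $j$ is not active, then $\mathbb E(|D^{-s}v|\mid\eta)\le2$. For such $\eta$, (E) gives
$$H_{j+s}(\eta)-H_j(\eta)=H([V^1]_{j+s}\mid V^0)\le C_0,$$
with $C_0$ independent of $s$. For any $j$, this difference is $O(s)$. Summing over $j<k$,
$$sH_k(\eta)-O(s^2)\le C_0k+O(s)\,\#\{j<k:\ j\text{ active}\}.$$
Fix $s\ge2C_0/c$. Then there is $\beta=\beta(c)>0$ such that, for large $k$,
$$\sum_{j<k}\mathbb P(\mathcal A_j)\ge\beta k.\tag{10}$$

**Step 2: the gain at an active level.** Let $q$ be a large integer and put $L=\lceil\lambda^{-q}\rceil$.

Choose $M$ so large that a binomial variable $B$ with parameters $(M,\frac12)$ satisfies
$$H(B\mid\lfloor B/L\rfloor)\ge\log L-1.$$
This is possible because ratios of consecutive binomial probabilities tend to $1$ in the bulk of the distribution.

Next choose $m=m(q,\theta)$ with the following property. Among $m$ independent $j$-pairs at an active level, with probability at least $1-1/q$, there are $M$ whose vectors have norm greater than $\theta$ and lie within $1/M$ of one another. Such an $m$ exists by the law of large numbers and the pigeonhole principle.

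For $j\ge q$ put $i=j-q$ and
$$\Delta_j=H_j(\eta^{*m}*\nu_x)-H_i(\eta^{*m}*\nu_x)\ge0.$$
Define integrable functions on $I$ by
$$g_0(t)=H_q(\nu_t),\qquad g_1(t)=\log L+H(\langle S'(t,\cdot)\rangle_{\ell^{-q}}).$$
We claim that
$$\mathbb E\Delta_j\ge\mathbb E[1_{\mathcal A_j^c}\,g_0(x_i)]+(1-1/q)\,\mathbb E[1_{\mathcal A_j}\,g_1(x_i)]-O_\theta(1),\tag{11}$$
with an error independent of $q$ and $m$.

Given $(x,\eta)$, let $W$ have law $\eta^{*m}$, independently of $\omega$, and put $R=W+Z$. Then $\Delta_j$ is the conditional entropy of $[R]_j$ given $[R]_i$. Further conditioning can only decrease it on average. All entropy errors below are bounded in expectation.

On $\mathcal A_j^c$, condition on $W$ and $\omega_1^i$. By (5), $R$ is a known vector plus $D^iZ_i$, and $Z_i$ has law $\nu_{x_i}$. By (E), this gives the first term of (11).

On $\mathcal A_j$, write $W=\sum_{l\le m}V_l^{e_l}$, with independent $j$-pairs and independent fair bits $e_l$. Condition on $\omega_1^i$ and on all the pairs. With probability at least $1-1/q$ we can select $M$ pairs as above. Otherwise we use the lower bound $0$.

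Let $v$ be the vector of one selected pair, and let $B$ be the sum of the selected bits. Condition also on the unselected bits and on $\lfloor B/L\rfloor$. With $J=B\bmod L$, we have
$$D^{-i}R=(\text{known vector})+Z_i+D^q(Jv+O(1)).$$
Here $J$ and $Z_i$ are conditionally independent. The two coordinates of $D^q(Jv+O(1))$ are $O(1)$ and $O(\ell^{-q})$. Therefore:

- $[R]_i$ has entropy $O(1)$;
- $[R]_j$ determines $\langle S_i'\rangle_{\ell^{-q}}$ up to $O(1)$ choices;
- $[R]_j$ and $Z_i$ together determine $J$ up to $O(1/\theta)$ choices.

Under this conditioning, the last two statements give
$$H([R]_j)\ge H(\langle S_i'\rangle_{\ell^{-q}})+H([R]_j\mid Z_i)-O(1)\ge H(\langle S_i'\rangle_{\ell^{-q}})+H(J)-O_\theta(1).$$
The average of $H(J)$ is at least $\log L-1$. This proves (11).

**Step 3: summing over levels.** For every $g\in L^1(I)$,
$$\mathbb E[g(x_i)\mid x,\eta]=\ell^{-i}\sum_{r=0}^{\ell^i-1}g\Big(\frac{x+r}{\ell^i}\Big)\longrightarrow\int g\quad\text{in }L^1 .$$
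This is clear for continuous $g$ and follows in general by density. The rate does not depend on $\eta$.

By Lemma 10 and (8), $\int g_0=hq+o(q)$ and $\int g_1=(\chi+\kappa)q+o(q)$. By (7), $\chi\ge h$. We can therefore fix $q$, and then $j_0$, so that (11) gives
$$\mathbb E\Delta_j\ge q\big(h+\kappa\,\mathbb P(\mathcal A_j)-\kappa\beta/4\big)\qquad(j\ge j_0).$$
Since $\sum_{j=q}^k\Delta_j\le qH_k(\eta^{*m}*\nu_x)$, (10) yields, for large $k$,
$$\mathbb EH_k(\eta^{*m}*\nu_x)\ge(h+\kappa\beta/2)k .$$

The Kaimanovich–Vershik inequality [KV] says that $H(X+Y+Y')-H(X+Y')\le H(X+Y)-H(X)$ for independent lattice variables of finite entropy. Iterating it for the indices of level-$k$ cells gives
$$H_k(\eta^{*m}*\nu_x)-H_k(\nu_x)\le m\big(H_k(\eta*\nu_x)-H_k(\nu_x)\big)+O_m(1).$$
As $\mathbb EH_k(\nu_x)=hk+o(k)$, the lemma follows with $\varepsilon=\kappa\beta/(4m)$. ∎

### 4.3. The first digits remain visible at fine scales

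**Lemma 12.** *There are an integer $C\ge2$ and $c_0>0$ such that, for large $N$,*
$$H([Z]_{CN}\mid[Z]_N,\ x,\ \sigma^N\omega)\ge c_0N.$$

*Proof.* Call the left side $Q_N$. By (7), we can fix $\tau>0$ with $(1-\tau)\log\ell>h$. Fix $C$ with $\lambda^{C-1}<1/\ell$.

Let $\omega^{(1)},\dots,\omega^{(r)}$ be new independent copies of $\omega$, and put
$$\Phi(t)=\big(S(t,\omega^{(l)})-S(t,\omega^{(1)})\big)_{l\le r}.$$
By (9), for uniform $t$ the probability that $\Phi'(t)$ exists and is nonzero tends to $1$ as $r\to\infty$. So we can fix $r$ and $\rho>0$ such that, with probability at least $1-\tau$,
$$|\Phi(t')-\Phi(t)|\ge\rho|t'-t|\qquad\text{for all }t'\in I\text{ with }|t'-t|<\rho.\tag{12}$$
This applies to $t=x_N$ for every $N$.

Put $Z^{(l)}=B_N+D^NZ(x_N,\omega^{(l)})$. Let $\mathcal T$ be the $\sigma$-algebra generated by $x$ and all the $\omega^{(l)}$. Given $\mathcal T$, the point $x_N$ is uniform on $\ell^N$ points with spacing $\ell^{-N}$.

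The cells $[Z^{(l)}]_{CN}$ determine $\Phi(x_N)$ up to an error $O(\lambda^{(C-1)N})=o(\ell^{-N})$. So for large $N$, at most $1+1/\rho$ candidates for $x_N$ both satisfy (12) and are compatible with these cells. The entropy of $x_N$ given $\mathcal T$ and the cells is thus at most $\tau N\log\ell+O_\rho(1)$. Hence
$$H\big(([Z^{(l)}]_{CN})_{l\le r}\mid\mathcal T\big)\ge(1-\tau)N\log\ell-O_\rho(1).$$

On the other hand, $\mathbb E|D^{-N}(Z^{(l)}-Z^{(1)})|=O(1)$. By (E) and Lemma 10, the level-$N$ cells have joint entropy at most $hN+o(N)$ given $\mathcal T$. Refining each of them to level $CN$ adds at most $Q_N$. Therefore
$$rQ_N\ge((1-\tau)\log\ell-h)N-o(N).\qquad∎$$

### 4.4. Proof of Proposition 9

Fix a large $k$, and let $N\to\infty$. For $N\le n<CN$ put
$$a_n=H([Z]_{n+k}\mid[Z]_n,x),\qquad b_n=H([Z]_{n+k}\mid[Z]_n,x,\sigma^N\omega).$$
Telescoping, together with Lemmas 10 and 12, gives
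$$\sum_n a_n=hk(C-1)N+o(N),\qquad\sum_n b_n\ge c_0kN-O(k^2).\tag{13}$$
Also $b_n=O(k)$. So there is $c>0$, independent of $k$, such that $b_n\ge2ck$ for at least $cN$ values of $n$ when $N$ is large.

We now exhibit a convolution at level $n$. Write $D^{-n}B_n=K+V$ with $K\in\mathbb Z^2$ and $V\in[0,1)^2$. Let $x^*$ be a new independent uniform point. Apply to it the inverse branches $\omega_{N+1},\dots,\omega_n$ in turn, and call the result $\tilde x$. Put $\tilde Z=Z(\tilde x,\sigma^n\omega)$.

Both $(\tilde x,\sigma^n\omega)$ and $(x_n,\sigma^n\omega)$ have law $dx\otimes P$, and $|\tilde x-x_n|\le\ell^{N-n}$. Approximating $Z$ in $L^1$ by uniformly continuous functions shows that
$$\mathbb E|D^{-k}(Z_n-\tilde Z)|\le1\qquad\text{for }n\ge N+n_0(k).$$
For these $n$, we may thus replace $D^{-n}Z=K+V+Z_n$ by $K+V+\tilde Z$ at level $k$, at a cost of $O(1)$.

Let $\mathcal G$ be generated by $x,x^*,\omega_{N+1}^n$ and $K$. Let $\eta$ be the conditional law of $V$ given $\mathcal G$. The tail $\sigma^n\omega$ is independent of $(\mathcal G,V)$, so $V+\tilde Z$ has conditional law $\eta*\nu_{\tilde x}$.

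By (E), both $H([Z]_n\mid K)$ and $H(K\mid[Z]_n)$ are $O(1)$. Consequently
$$a_n\ge H([Z]_{n+k}\mid\mathcal G)-O(1)=\mathbb EH_k(\eta*\nu_{\tilde x})-O(1),$$
$$b_n\le H([Z]_{n+k}\mid\mathcal G,\sigma^n\omega)+O(1)=\mathbb EH_k(\eta)+O(1),$$
with constants independent of $k$.

Convolution decreases $H_k$ by at most $O(1)$. So $a_n\ge hk-o(k)$ for all these $n$. When $b_n\ge2ck$, Lemma 11 improves this to $a_n\ge(h+\varepsilon)k-O(1)$.

Insert these bounds in (13), divide by $N$, and let $N\to\infty$. We obtain
$$hk(C-1)\ge hk(C-1)+c\varepsilon k-o(k).$$
This is false for large $k$, which proves Proposition 9. ∎

## 5. Proof of Theorem 1

**Part (b).** Suppose that $\mu$ is singular. By Proposition 9, $S'=w(x)$ for some $w\in L^1$. By (5),
$$u'(x)=\ell\,w(\ell x)-\lambda w(x)\quad\text{a.e.}\tag{14}$$
Put $v(x)=\int_0^xw$. Then $s(x)=u(x)-v(\ell x\bmod1)+\lambda v(x)$ has derivative zero almost everywhere.

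**Part (a), sufficiency.** Suppose that $u$ is Lipschitz on $\mathbb T$, that $\ell\lambda>1$, and that $\mu$ is singular. Then $w$ is bounded. Integrating (14) over $\mathbb T$ gives $(\ell-\lambda)\int w=0$. So $v$ is Lipschitz on $\mathbb T$. Hence $s$ is Lipschitz, and therefore constant. Adding $s/(1-\lambda)$ to $v$ gives $u(x)=v(\ell x)-\lambda v(x)$.

**Part (a), necessity.** If such a $v$ exists, then $S=v(x)$ and $\mu$ is singular. If $\ell\lambda<1$, the $n$-th image of a trapping annulus has area $O((\ell\lambda)^n)$, so $\mu$ is again singular.

It remains to exclude a density $\varrho$ when $\ell\lambda=1$. In that case $T$ preserves area locally, so $\varrho(p)=\sum_{Tp'=p}\varrho(p')$. With $\phi(t)=t/(1+t)$,
$$\int\phi\Big(\sum_{Tp'=p}\varrho(p')\Big)dp=\int\phi(\varrho)=\int\sum_{Tp'=p}\phi(\varrho(p'))\,dp .$$
Since $\phi$ is strictly subadditive, almost every point has at most one preimage where $\varrho>0$. This has two consequences. First, $\varrho\circ T=\varrho$ holds $\mu$-a.e., so $\varrho$ is bounded by ergodicity. Second, $(x,S)$ determines $\omega$, so $S'=F(x,S)$ for a bounded function $F$.

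Extend $S$ to $x\in\mathbb R$ by the same series, and regard $\omega$ as an $\ell$-adic integer. Then $S(x+1,\omega)=S(x,\omega+1)$. The function
$$Q(x,y)=P(S(x,\omega)\le y)$$
is $1$-periodic in $x$ and has distributional gradient $(-F\varrho,\varrho)$. It therefore has a Lipschitz representative.

Since $\mu$ is absolutely continuous, the chain rule holds almost everywhere along almost every curve $S(\cdot,\omega)$. It shows that $Q(x,S(x,\omega))=\zeta(\omega)$ does not depend on $x$. Then $\zeta(\omega+1)=\zeta(\omega)$, so $\zeta$ is constant by ergodicity of the odometer.

But for almost every $x$, $Q(x,\cdot)$ is the continuous distribution function of $S(x,\cdot)$. So $\zeta$ is uniformly distributed on $[0,1]$, a contradiction.

**Part (a), finiteness.** This is the power series argument of [BKRU, dLS]. If $u$ is not constant, there is an integer $k$, not divisible by $\ell$, such that
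$$U(z)=\sum_{j\ge0}\hat u(k\ell^j)z^j\not\equiv0.$$
The series converges for $|z|<\ell$ because $u$ is Lipschitz. If $u(x)=v(\ell x)-\lambda v(x)$, then $U(z)=(z-\lambda)\sum_j\hat v(k\ell^j)z^j$, so $U(\lambda)=0$. The function $U$ has only finitely many zeros in $[0,1]$. ∎

For example, if $u(x)=\cos2\pi x$ and $k=1$, then $U\equiv\frac12$. So in this case $\mu$ is absolutely continuous exactly when $\ell\lambda>1$.
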